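\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\bigskip}
\newcommand{\C}{\mathbb C}
\newcommand{\bO}{\overline{\Omega}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Anti-Self-Dual Einstein Metrics\\ on Pseudoconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $h$ be a metric of Ricci curvature $-3h$ on the interior of a compact
4-manifold with boundary. It is called {\em Poincar\'e-Einstein} if
$\varrho^2h$ extends as a smooth metric to the boundary, where $\varrho$ is a
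defining function. How can one produce such metrics on the 4-ball with
self-dual Weyl curvature $W_+\equiv 0$?

Close to the hyperbolic metric, this is well understood. LeBrun \cite{leb91}
found an infinite-dimensional family of deformations, and Biquard \cite{biq}
determined all the nearby solutions by proving the positive frequency
conjecture. Roughly speaking, they depend on one free function of three
variables. Far from the hyperbolic metric, the known constructions rely on
symmetry. The metrics of Pedersen \cite{ped} and Hitchin \cite{hit} are
$SU(2)$-invariant, and those of Calderbank, Pedersen and Singer \cite{cp,cs}
are toric. The best results to date assume only a circle action, which reduces
the problem to the $SU(\infty)$ Toda equation. In this way Li and Liu
\cite{ll}, on disk bundles, and Chang and Liu \cite{cl}, on the ball, have
obtained non-perturbative families depending on a function of two variables.
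The scarcity of large-scale existence results is pointed out in
\cite{bcgp,ll}. To our knowledge, no boundary-value problem for these metrics
has been solved without assuming either symmetry or smallness. The purpose of
this article is to solve one.

Throughout, $\Omega\subset\C^2$ is a bounded, strictly pseudoconvex domain
with smooth boundary, and $r$ is a strictly plurisubharmonic defining function,
negative on $\Omega$. Holomorphic objects on $\Omega$ are understood to be
smooth up to the boundary. A holomorphic vector field $\xi$ is
{\em transverse} if the complex function $\xi r$ has no zeros on $\p\Omega$.
A {\em transverse foliation} is such a field, taken modulo multiplication by
nowhere-zero holomorphic functions.

By a {\em Przanowski metric} on $\Omega$ we mean a Poincar\'e-Einstein metric
which is Hermitian for the standard complex structure and has $W_+\equiv0$.
Its associated 2-form $\omega$ satisfies $d\omega=\theta\wedge\omega$, where
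$\theta$ is the Lee form. We will see that the complex lines spanned by the
vector field dual to $\theta$ form a transverse foliation, which we call the
{\em Lee foliation}. The main result says that the domain and the foliation can
be prescribed.

\begin{main}
Let $\xi$ be a holomorphic vector field on $\Omega$ whose real part points
strictly outward along $\p\Omega$. Then $\bO$ is diffeomorphic to the closed
4-ball, and $\Omega$ carries exactly one Przanowski metric whose Lee foliation
is generated by $\xi$. For an open dense set of domains, this metric has no
non-zero Killing field.
\end{main}
For example, $\Omega$ can be any strongly convex domain, foliated by the
complex lines through any one of its points. The free function of three
variables is now the shape of $\p\Omega$, and it need not be small. On the
round ball the hypothesis on $\re\xi$ can be dropped, and one obtains a
complete classification:

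\begin{main}
The Lee foliation defines a bijection between Przanowski metrics on the unit
ball in $\C^2$ and transverse foliations of the ball.
\end{main}

The proof uses an identity with a counterpart in LeBrun's work \cite{leb} on compact
Einstein Hermitian surfaces. When $W_+\not\equiv0$, such a metric is
$h=s^{-2}g$, where $g$ is K\"ahler with scalar curvature $s$. LeBrun computed
the Ricci form $\hat\rho$ of the volume form $s^{-2}d\mu_g$. In terms of $h$,
his result reads
\begin{equation}\label{key}
\hat\rho=\frac{k+2s^3}{12}\,\omega+\frac14|\theta|^2\,\omega^\perp ,
\end{equation}
where $k$ is the scalar curvature of $h$, and $\omega^\perp$ is the part of
$\omega$ orthogonal to $\theta$ and $J\theta$. He used this to show that the
anti-canonical bundle is ample. We will work in the other case,
$W_+\equiv0$, where there is in general neither a conformal K\"ahler metric
nor a Killing field. Nevertheless (\ref{key}) survives, with $s=0$, and we
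will read it in the opposite direction, as a formula for $\omega$ in terms of
an unknown volume form. The Einstein condition then becomes a complex
Monge-Amp\`ere equation, whose local form is due to Przanowski \cite{prz}.
Theorem A is thus an anti-self-dual counterpart of the Cheng-Yau theorem
\cite{cy} on complete K\"ahler-Einstein metrics. The new difficulty is that
the right-hand side of the equation involves the gradient of the unknown, and
might vanish. It is overcome by the two formul{\ae} of Lemma \ref{ident}.

Our results do not give an intrinsic test for a conformal structure on $S^3$
to bound an anti-self-dual Einstein metric. The final section explains what
they do say about the conformal infinity.

\section{Hermitian Metrics with $W_+=0$}

In this section, the problem is reduced to a single scalar equation. The local
theory is known \cite{prz,wood,ag,hog}, but we need a version which is global
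and holds up to the boundary. We start from the standard description of the
curvature of $\wedge^+$; cf. \cite{ahs,fine}.

\begin{lem}[Atiyah-Hitchin-Singer]\label{frame}
Let $h$ be an almost-Hermitian metric on a 4-manifold, with 2-form $\omega$,
and let $\Sigma$ be a $(2,0)$-form with $\Sigma\wedge\bar\Sigma=2\omega^2$.
There are a unique complex 1-form $\alpha$ and a unique real 1-form $\beta$
such that
\begin{equation}\label{first}
d\Sigma=-i\beta\wedge\Sigma+i\alpha\wedge\omega,\qquad
d\omega=\tfrac i2(\Sigma\wedge\bar\alpha-\alpha\wedge\bar\Sigma),
\end{equation}
namely the connection forms of $\wedge^+$. The metric has $W_+=0$ and Ricci
curvature $-3h$ if and only if
\begin{equation}\label{second}
\Sigma=d\alpha+i\beta\wedge\alpha,\qquad
\omega=d\beta+\tfrac i2\alpha\wedge\bar\alpha .
\end{equation}
\end{lem}

Notice that (\ref{first}) follows from (\ref{second}) by differentiation. If
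$J$ is integrable, $d\Sigma$ has type $(2,1)$, so $\alpha$ has type $(1,0)$.
At any point we may then choose a coframe with
$\omega=\frac i2\sum e^j\wedge\bar e^j$, $\Sigma=e^1\wedge e^2$ and
$\alpha=\lambda e^1$, and (\ref{first}) gives
$\theta^{1,0}=-\bar\lambda e^2$. Hence the kernel of $\alpha$ contains the
vector dual to $\theta$, and
\begin{equation}\label{lee}
\tfrac i2\alpha\wedge\bar\alpha=\tfrac14|\theta|^2\omega^\perp,\qquad
\alpha\wedge\theta^{1,0}=-\tfrac14|\theta|^2\Sigma,\qquad
i\alpha\wedge\omega=\tfrac12\theta^{0,1}\wedge\Sigma .
\end{equation}
The second equation of (\ref{second}) is therefore (\ref{key}), with
$\hat\rho=-d\beta$, $k=-12$ and $s=0$.

Now let $\xi=\xi^j\p_j$ be a holomorphic vector field, and set
$$\phi=\xi^1dz^2-\xi^2dz^1,\qquad \kappa=\p_j\xi^j .$$
Given a real function $u$ and a positive function $f$, write
$$p=\kappa+\xi u,\qquad A=u_{j\bar k}\xi^j\bar\xi^k,\qquad
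\omega_{j\bar k}=u_{j\bar k}+2fe^u\phi_j\bar\phi_k ,$$
and $\omega=i\omega_{j\bar k}dz^j\wedge d\bar z^k$. The equation to be studied
is
\begin{equation}\label{P}
\det(\omega_{j\bar k})=fe^u|p|^2,\qquad (\omega_{j\bar k})>0 .
\end{equation}
In particular, $p$ has no zeros. Since
$\det(\omega_{j\bar k})=\det(u_{j\bar k})+2fe^uA$, the equality in (\ref{P})
may also be written as
\begin{equation}\label{P2}
\det(u_{j\bar k})=fe^u(|p|^2-2A).
\end{equation}
If $e^u$ is regarded as the density of a volume form, then $p$ is the
divergence of $\xi$, and everything is invariant under holomorphic changes of
coordinates. Moreover, $\omega$ and (\ref{P}) are unchanged if $(\xi,u)$ is
replaced by $(g\xi,u-\log|g|^2)$, with $g$ holomorphic and nowhere zero. The
geometric case is $f=1$; other choices are needed for the continuity method.

\begin{lem}[Przanowski]\label{prz}
If $u$ solves (\ref{P}) with $f=1$, the Hermitian metric defined by $\omega$
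has $W_+=0$ and Ricci curvature $-3h$.
\end{lem}
\begin{proof}
Put $\alpha=2e^{u/2}\phi$ and $\beta=\frac i2(\bp u-\p u)$. Then
$\omega=d\beta+\frac i2\alpha\wedge\bar\alpha$, while
$$\Sigma:=d\alpha+i\beta\wedge\alpha=2e^{u/2}p\,dz^1\wedge dz^2 .$$
Equation (\ref{P}) says exactly that $\Sigma\wedge\bar\Sigma=2\omega^2$. Thus
(\ref{second}) holds, hence so does (\ref{first}), and Lemma \ref{frame}
applies.
\end{proof}

We will always write $v=e^{-u/2}$. As a check on the constants, take
$\xi=z^j\p_j$ and $v=1-|z|^2$. Then $p=2/v$ and
$\omega_{j\bar k}=2\delta_{jk}/v^2$, so (\ref{P}) holds with $f=1$, and
$h=4|dz|^2/(1-|z|^2)^2$ is the hyperbolic metric.

Let us call $v\in C^\infty(\bO)$ a {\em positive defining function} if $v>0$
on $\Omega$, while $v=0$ and $dv\neq0$ on $\p\Omega$.

\begin{prop}\label{reduce}
The Przanowski metrics on $\Omega$ are exactly the metrics given by Lemma
\ref{prz} with $\xi$ transverse and $v$ a positive defining function. The Lee
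foliation is generated by $\xi$.
\end{prop}
\begin{proof}
For a positive defining function $v$, the matrix
\begin{equation}\label{H}
H_{j\bar k}:=v^2\omega_{j\bar k}
=-2vv_{j\bar k}+2v_jv_{\bar k}+2f\phi_j\bar\phi_k
\end{equation}
is smooth on $\bO$. At a boundary point it is positive-definite precisely when
$\p v\wedge\phi\neq0$, that is, when $\xi v\neq0$. This proves one direction.

Conversely, let $h$ be a Przanowski metric, and put $\varrho=-r$. Choose
$\Sigma=\varrho^{-2}G\,dz^1\wedge dz^2$ with $G$ smooth and positive on $\bO$.
Since $\varrho^2\omega$ is smooth and positive on $\bO$, both
$\theta+2\,d\log\varrho$ and $\varrho\alpha$ are smooth there. By
(\ref{first}) and (\ref{lee}),
$$i\beta^{0,1}=-\bp\log(\varrho^{-2}G)+\tfrac12\theta^{0,1},$$
so $i\beta^{0,1}-\bp\log\varrho$ is smooth on $\bO$. It is $\bp$-closed,
because $d\beta$ has type $(1,1)$. By Kohn's theorem \cite{kohn}, it equals
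$\bp U$ for some $U\in C^\infty(\bO)$. After multiplying $\Sigma$ by
$e^{i\im U}$, we therefore have $i\beta^{0,1}=\bp\log v$, where
$v=\varrho e^{\re U}$. The $(1,1)$-part of the first equation of
(\ref{second}) now says that $\phi=v\alpha/2$ is holomorphic. Thus $\alpha$
and $\beta$ have the form used in Lemma \ref{prz}, and (\ref{P}) follows. On
the boundary $\varrho\theta=-2\,d\varrho$ and $|\theta|\neq0$, so the middle
equation of (\ref{lee}) shows that $\xi$ is transverse.

Finally, $\xi$ spans the kernel of $\alpha$ wherever $\alpha\neq0$. The zeros
of a transverse field form a compact analytic subset of $\Omega$, and so are
finite in number. By Hartogs' theorem, $\xi$ is therefore determined by $h$ up
to a nowhere-zero holomorphic factor.
\end{proof}

For a solution of (\ref{P}), set
$$\Delta=\omega^{j\bar k}\p_j\p_{\bar k},\qquad q=\frac{A}{|p|^2},\qquad
P=1-2q=\frac{\det(u_{j\bar k})}{\det(\omega_{j\bar k})} .$$
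Then $\Delta u=1+P$. The matrix $(u_{j\bar k})$ agrees with
$(\omega_{j\bar k})$ on the kernel of $\phi$, and so always has a positive
eigenvalue. Hence $u$ is strictly plurisubharmonic exactly where $P>0$. When
$f=1$, (\ref{lee}) gives $|\theta|^2=4(1-P)$, and the condition becomes
$|\theta|<2$.

The next lemma is what makes a global theory possible.

\begin{lem}\label{ident}
Let $u$ be a smooth solution of (\ref{P}) on $\Omega$. Then
\begin{equation}\label{harm}
\Delta\log|vp|^2=2P\,\re\frac{\xi\log f}{p}.
\end{equation}
Moreover, near any point where $\xi\neq0$ there is a constant $C$ with
\begin{equation}\label{boch}
\Delta\log q\geq-C\,(|P|+|d\log q|).
\end{equation}
\end{lem}
\begin{proof}
By continuity it is enough to work where $\xi\neq0$. Take coordinates with
$\xi=\p_1$, so that $\phi=dz^2$, $p=u_1$ and $A=p_{\bar1}>0$. Put
$\sigma=(u+\log f)_1=p+\xi\log f$, and note that $fe^u\omega^{2\bar2}=q$.
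Applying $\p_1$ to the logarithm of (\ref{P}) gives
$$\Delta p+2q\sigma=\sigma+\frac{p_1}{p}+\frac{A}{\bar p}.$$
Since $p_{\bar k}=\omega_{1\bar k}$, we have
$\omega^{j\bar k}p_jp_{\bar k}=p_1$, and so
$$\Delta\log p=P\sigma/p+q .$$
Taking twice the real part and subtracting $\Delta u=1+P$ proves (\ref{harm}).

Next apply $\p_1\p_{\bar1}$ to the logarithm of (\ref{P}). This yields
$$\Delta A+2q(\sigma_{\bar1}+|\sigma|^2)-|\p_1\omega|^2_\omega
=\sigma_{\bar1}+2\re\Big(\frac{A_1}{p}-\frac{Ap_1}{p^2}\Big).$$
With $y=\p_1\log q$, the last term equals $2A\re(y/p)+2Aq$. By a change
$z^1\mapsto z^1+cz^2$ we may arrange that $\omega_{1\bar2}=0$ at the point in
question. There $\p_1\log\omega_{2\bar2}=\sigma-y$ by (\ref{P}), while
$\p_1\omega_{j\bar1}=A_j$. Hence
$$|\p_1\omega|_\omega^2\geq A^{-1}|\p A|^2_\omega+|\sigma-y|^2 ,$$
and consequently
$$A\,\Delta\log A\geq P(\sigma_{\bar1}+|\sigma|^2)+2Aq
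+2\re\big(y\,(A/p-\bar\sigma)\big).$$
Divide by $A$ and subtract $\Delta\log|p|^2=2q+2P\re(\sigma/p)$. The terms
$2q$ cancel, and each remaining term has a factor of $P$ or $y$.
\end{proof}

\section{The Dirichlet Problem}

Fix a transverse field $\xi$. We want a solution of (\ref{P}) which tends to
$+\infty$ at the boundary, and it is convenient to take $v$ as the unknown. For
Hermitian $2\times2$ matrices, define $\langle\;,\;\rangle$ by
$\det(X+Y)=\det X+\langle X,Y\rangle+\det Y$. Write $N=(-2v_{j\bar k})$ and
$V=(v_jv_{\bar k})$, so that $(u_{j\bar k})=v^{-1}N+2v^{-2}V$, and set
\begin{eqnarray*}
\cM[v]&=&v^3\det(u_{j\bar k})\;=\;v\det N+2\langle N,V\rangle,\\
\cL[v]&=&v(|p|^2-2A)\;=\;|\kappa|^2v-4\re(\bar\kappa\,\xi v)
+4v_{j\bar k}\xi^j\bar\xi^k .
\end{eqnarray*}
Up to a constant, $\cM$ is Fefferman's operator \cite{fef}. Equation
(\ref{P2}) becomes
\begin{equation}\label{D}
\cM[v]=f\,\cL[v].
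\end{equation}
This makes sense on all of $\bO$. The linearization of $\cM-f\cL$ has principal
part $\psi\mapsto-2\langle(\psi_{j\bar k}),H\rangle$, with $H$ as in
(\ref{H}). By transversality, it remains elliptic at the boundary.

Call a positive defining function $v$ {\em admissible} if $-\log v$ is strictly
plurisubharmonic on $\Omega$ and $\cL[v]>0$ on $\bO$. By strict
pseudoconvexity, any positive defining function satisfies $\cM[v]>0$ on
$\p\Omega$, and $N+tV>0$ near $\p\Omega$ for large $t$. The first condition
therefore says that $N+\min(2/v,t)V>0$ on the compact set $\bO$, for large
$t$. In particular, both conditions persist under $C^2$-small perturbations
vanishing on $\p\Omega$, and also when a small $\epsilon>0$ is added to $v$.
Any admissible function solves (\ref{D}) for some smooth $f>0$ on $\bO$.

\begin{lem}\label{comp}
Let $w$ be admissible, with $\cM[w]=f_w\cL[w]$. Let $f>0$ be smooth on $\bO$,
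and let $u\in C^2(\Omega)$ be any solution of (\ref{P}) tending to $+\infty$ at
$\p\Omega$. Then
$$\min\,(f/f_w)\leq(v/w)^2\leq\max\,(f/f_w).$$
\end{lem}
\begin{proof}
Let $\tilde v=w+\epsilon$, and mark the associated quantities with a tilde. The
ratio $v/\tilde v$ has an interior maximum. There $p=\tilde p$ and
$(u_{j\bar k})\geq(\tilde u_{j\bar k})>0$, so (\ref{P2}) gives
$$\det(\tilde u_{j\bar k})\leq fv^{-2}(|\tilde p|^2-2\tilde A).$$
In other words, $(v/\tilde v)^2\leq f\cL[\tilde v]/\cM[\tilde v]$ at this
point.

Now let $\tilde v=w-\epsilon$ instead. The ratio $\tilde v/v$ has a positive
interior maximum, at which $p=\tilde p$ and
$(u_{j\bar k})\leq(\tilde u_{j\bar k})$. There
$$|p|^2-2A\geq|\tilde p|^2-2\tilde A>0 ,$$
so $P>0$ and $(u_{j\bar k})>0$. Hence
$\det(u_{j\bar k})\leq\det(\tilde u_{j\bar k})$, and (\ref{P2}) gives
$(v/\tilde v)^2\geq f\cL[\tilde v]/\cM[\tilde v]$ at this point. In both
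cases, let $\epsilon\to0$.
\end{proof}

Suppose for the rest of this section that an admissible function $v_0$ exists.
Put $f_0=\cM[v_0]/\cL[v_0]$, and let $v$ be an admissible solution of
(\ref{D}) with $f=f_0^\tau$, $0\leq\tau\leq1$. Thus $0<P\leq1$. Positive
constants $c$, $C$ will be independent of $\tau$ and $v$, and $X\approx Y$
will mean $cY\leq X\leq CY$. Lemma \ref{comp} says that
$v\approx v_0\approx-r$. We can now show that the equation does not
degenerate.

\begin{lem}\label{grad}
One has $|vp|\approx1$, and hence $\det(\omega_{j\bar k})\approx v^{-4}$.
\end{lem}
\begin{proof}
The function $vp=\kappa v-2\xi v$ is smooth on $\bO$. Since $v\approx v_0$ and
$\xi$ is transverse, $|vp|\approx1$ on $\p\Omega$. The bounded
plurisubharmonic function $\psi=-\sqrt{-r}$ has
$\det(\psi_{j\bar k})\geq c\,r^{-2}$. By the arithmetic-geometric mean
inequality and (\ref{P}),
$$\Delta\psi\geq2\left(\frac{\det(\psi_{j\bar k})}{fv^{-2}|p|^2}\right)^{1/2}
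\geq\frac{c}{|p|}.$$
But the right-hand side of (\ref{harm}) is at most $C/|p|$ in absolute value.
For a large constant $M$, both functions $M\psi\pm\log|vp|^2$ therefore have
positive Laplacian, and attain their maxima on the boundary.
\end{proof}

The next estimate follows the pattern of Aubin and Yau \cite{aub,yau}. As in
\cite{ps}, a convex function of the potential is used to absorb gradient
terms. The pure second derivatives of $u$, which enter through $\p p$, are
controlled by (\ref{harm}).

\begin{lem}\label{C2}
The eigenvalues of $H=(v^2\omega_{j\bar k})$ lie between $c$ and $C$.
\end{lem}
\begin{proof}
Norms and traces without a subscript are Euclidean. Let
$T=\sum u_{l\bar l}$ and $S=v^2T$. By Lemma \ref{grad}, it suffices to bound
$S$ from above. Put $\eta=u-u_0$, where $u_0=-2\log v_0$, and choose
$C_0\geq|\eta|$. For a constant $B\geq1$ to be fixed later, consider
$$\log S+|vp|^2+\Psi,\qquad \Psi=e^{B(C_0-\eta)}\geq1 .$$
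This is continuous on $\bO$, and the last two terms are bounded, so it is
enough to bound $S$ at a maximum point. On the boundary $S=2|\p v|^2\leq C$. We
may thus assume that the point is interior, and that $S\geq1$ there. In what
follows, $c$ and $C$ do not depend on $B$. Write
$$a=|\p\log T|_\omega,\qquad b=|\p\eta|_\omega,\qquad
y=\big|\p\log|vp|^2\big|_\omega .$$
We have $T\leq\tr\omega\leq(1+C/S)T$, and
$\tr\omega^{-1}=\tr\omega/\det\omega\approx v^2S$. Since $|\p u_0|\leq C/v$,
it follows that
\begin{equation}\label{du}
|\p u|^2\leq CT(1+b^2),\qquad |\p u|_\omega\leq b+C\sqrt S .
\end{equation}

Let $F_{j\bar k}=2fe^u\phi_j\bar\phi_k$ and
$Q=\sum_l|\p_l\omega|^2_\omega$. The Euclidean Laplacian of the logarithm of
(\ref{P}) is the identity
\begin{equation}\label{lapT}
\Delta T=Q+T+\sum_l\left[(\log f)_{l\bar l}-\tr_\omega\p_l\p_{\bar l}F
+2\re\Big(\frac{p_{l\bar l}}{p}-\frac{p_lp_{\bar l}}{p^2}\Big)\right].
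\end{equation}
We first estimate the terms involving $F$. With
$\phi_{j;l}=\p_l\phi_j+(u+\log f)_l\phi_j$,
$$\p_lF_{j\bar k}=2fe^u\phi_{j;l}\bar\phi_k,\qquad
\p_l\p_{\bar l}F_{j\bar k}=(u+\log f)_{l\bar l}F_{j\bar k}
+2fe^u\phi_{j;l}\overline{\phi_{k;l}} .$$
Let $Z_j=\sum_l\p_lF_{j\bar l}$. Because $\tr_\omega F=1-P\leq1$, (\ref{du})
gives
$$\sum_l\tr_\omega\p_l\p_{\bar l}F\leq CT(1+b^2),\qquad
|Z|_\omega\leq CT(1+b).$$
Now $\sum_l\p_l\omega_{j\bar l}=T_j+Z_j$. In unitary coordinates which
diagonalize $\omega$, the Cauchy-Schwarz inequality shows that
$|\p T+Z|^2_\omega\leq Q\tr\omega$. Hence
$$Q/T\geq a^2-Ca^2/S-Ca(1+b).$$

We turn to the terms involving $p$. From
$p_{\bar l}=\xi^ju_{j\bar l}=\xi^j\omega_{j\bar l}$ and $A\leq|p|^2/2$, we get
$$|\bp p|^2\leq|p|^2T,\qquad |\bp p|_\omega=|\xi|_\omega\leq|p|,\qquad
\Big|\sum_lp_{l\bar l}-\xi T\Big|\leq CT .$$
Thus $|\sum p_{l\bar l}/p|\leq CT(1+a)$. Also
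$|\p p|\leq C\sqrt T\,|\p p|_\omega$, and
$|\p p|_\omega\leq|p|\,(y+|\p u|_\omega+1)$, so that
$$\Big|\sum_lp_lp_{\bar l}/p^2\Big|\leq CT(y+b+\sqrt S).$$
Substituting all this into (\ref{lapT}), and using $\log S=\log T-u$ and
$\Delta u\leq2$, we obtain
\begin{equation}\label{e1}
\Delta\log S\geq-C\big(a^2/S+a(1+b)+y+b^2+S\big).
\end{equation}

The other two terms of our function supply the positivity. By (\ref{harm}) and
Lemma \ref{grad},
\begin{equation}\label{e2}
\Delta|vp|^2\geq cy^2-C .
\end{equation}
By transversality, $((u_0)_{j\bar k})+F\geq cv^{-2}I$, so that
$\Delta u_0\geq cS-1$. Hence
\begin{equation}\label{e3}
\Delta\Psi\geq B\Psi(cS-C)+B^2\Psi b^2 .
\end{equation}
At the maximum, the vanishing of the gradient gives
$a\leq C(\sqrt S+y+B\Psi b)$. Adding (\ref{e1}), (\ref{e2}) and (\ref{e3}), we
conclude that
$$0\geq(cB\Psi-C)S-CB\Psi+\Big(c-\frac CS\Big)y^2
+B\Psi\Big(B-C-\frac{CB\Psi}{S}\Big)b^2 .$$
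Fix $B$ so that $cB\geq2C$ and $B\geq2C$. Then $1\leq\Psi\leq e^{2BC_0}$, and
the right-hand side is positive once $S$ exceeds a fixed constant.
\end{proof}

\begin{lem}\label{smooth}
All derivatives of $v$ are bounded on $\bO$, uniformly in $\tau$.
\end{lem}
\begin{proof}
Let $x\in\Omega$ have distance $2\delta$ from the boundary. On the unit ball,
put $\hat u(z)=u(x+\delta z)+2\log\delta$. This function and its Euclidean
Laplacian are bounded, so it is locally bounded in $C^{1,\gamma}$ for every
$\gamma<1$. It solves
$$\det(\hat u_{j\bar k}+2fe^{\hat u}\phi_j\bar\phi_k)=fe^{\hat u}|\delta p|^2,$$
where $\delta p=\delta\kappa+\xi^j\hat u_j$ has modulus $\approx1$. We use the
following form of the Evans-Krylov theorem \cite{twwy}: if
$\hat u_{j\bar k}+\chi_{j\bar k}$ is positive with determinant $e^\psi$, then
bounds on $\hat u$, on its Laplacian, and on H\"older norms of $\chi$ and
$\psi$ imply an interior H\"older bound on the second derivatives of $\hat u$.
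Together with the Schauder estimates, this gives
\begin{equation}\label{int}
|\nabla^mv|\leq C_m\delta^{1-m},\qquad m\geq0 .
\end{equation}

Let $H_0=H-vN\geq0$. Equation (\ref{D}) can be written as
\begin{equation}\label{lin}
\tfrac12\langle N,H+H_0\rangle=f\big(|\kappa|^2v-4\re(\bar\kappa\,\xi v)\big).
\end{equation}
By Lemma \ref{C2} and (\ref{int}), this is a uniformly elliptic linear equation
for $v$, with bounded coefficients and bounded right-hand side. It remains so
when the boundary is flattened. Krylov's boundary estimate
\cite[Theorem 9.31]{gt} then says that, for some $\gamma\in(0,1)$, the
oscillation of $v/r$ within distance $R$ of a boundary point is at most
$CR^\gamma$. So on the ball of radius $\delta$ about $x$ we have
$|v-\lambda r|\leq C\delta^{1+\gamma}$, for a bounded constant $\lambda$.
Interpolating with the case $m=6$ of (\ref{int}), we find that
$$|\nabla^2v|\leq C\delta^{\gamma/2-1},\qquad
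|\nabla^3v|\leq C\delta^{\gamma/2-2}.$$
The gradients of $\nabla v$ and of $v\nabla^2v$ are thus
$O(\delta^{\gamma/2-1})$, so both are bounded in $C^{\gamma/2}(\bO)$. The same
is then true of the coefficients and the right-hand side of (\ref{lin}). The
global Schauder estimate now bounds $v$ in $C^{2,\gamma/2}(\bO)$, and higher
bounds follow by differentiating (\ref{D}).
\end{proof}

These estimates reduce the existence problem to a pair of differential
inequalities:

\begin{thm}\label{crit}
Let $\xi$ be a transverse field on $\Omega$. Then $\xi$ generates the Lee
foliation of a Przanowski metric with $|\theta|<2$ if and only if there is an
admissible function. In that case, no other Przanowski metric on $\Omega$ has
the same Lee foliation.
\end{thm}
\begin{proof}
If such a metric exists, the function $v$ of Proposition \ref{reduce} has
$P>0$, and so is admissible. Conversely, given an admissible $v_0$, consider
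the set of $\tau\in[0,1]$ for which (\ref{D}) has an admissible solution with
$f=f_0^\tau$. It contains $\tau=1$.

To see that this set is open, let $L$ be the linearization of $\cM-f\cL$ at a
solution $v$. Since $\cM$ is cubic and $\cL$ is linear, $Lv=2\cM[v]>0$.
Suppose that $L\psi=0$, where $\psi\not\equiv0$ vanishes on $\p\Omega$.
Changing its sign if necessary, we have $t=\max_{\bO}(\psi/v)>0$. Then
$tv-\psi$ is a non-negative strict supersolution, which either has an interior
zero or has vanishing gradient at a boundary point. This contradicts the strong
maximum principle or the Hopf lemma. The Dirichlet problem for $L$, having
index zero, is therefore uniquely solvable in H\"older spaces. The implicit
function theorem gives solutions for nearby $\tau$, which are smooth on $\bO$
by elliptic regularity, and admissible.

To see that the set is closed, use Lemma \ref{smooth} to pass to a smooth limit
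$v$. This is a positive defining function, it solves (\ref{P}) by Lemma
\ref{C2}, and it has $P\geq0$. We must show that $P>0$. At a zero of $P$ we
have $q=\frac12$, and so $\xi\neq0$. Near such a point, $\mu=\log2q\leq0$
satisfies $P\leq-\mu$, and (\ref{boch}) gives
$$\Delta\mu+C|d\mu|-C\mu\geq0 .$$
By the strong maximum principle, $\mu$ vanishes identically nearby. The zero
set of $P$ is thus open and closed in $\Omega$. It is empty, because $P>0$ near
the boundary. Hence $\cM[v]>0$ on $\bO$, and $v$ is admissible.

The solution at $\tau=0$ gives the required metric, by Proposition
\ref{reduce}. Any other Przanowski metric with the same Lee foliation comes
from a solution of (\ref{P}) with the same $\xi$. Lemma \ref{comp}, with
$f=f_w=1$, shows that the two solutions coincide.
\end{proof}

\section{Transverse Foliations}

It remains to find admissible functions. The two conditions pull in opposite
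directions, since $\cL[v]>0$ is an upper bound for $A$. Where $\xi\neq0$ this
can be arranged by making the gradient of $u$ large. Near a zero of $\xi$, we
will instead make $A$ small by averaging along the leaves.

\begin{lem}\label{adm}
Suppose that $\xi$ vanishes at $0\in\Omega$, and that the eigenvalues of its
linear part have positive real parts. Suppose there is a strictly
plurisubharmonic $\psi\in C^\infty(\bO)$ such that
\begin{itemize}
\item[{\rm (i)}] $\xi\psi\neq0$ on $\bO-\{0\}$;
\item[{\rm (ii)}] $\re\xi\psi>0$ on a punctured neighborhood of $0$; and
\item[{\rm (iii)}] $\re(\overline{\xi\psi}\;\xi r)>0$ on $\p\Omega$.
\end{itemize}
Then there is an admissible function.
\end{lem}
\begin{proof}
Choose a Hermitian norm for which the linear part of $\xi$ has positive-definite
real part, and let $\ell=\log\|z\|^2$. On a punctured neighborhood of $0$,
$$\re\kappa\geq c,\qquad \re\xi\ell\geq c,\qquad |\xi\ell|\leq C ,$$
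for a constant $c>0$ which we now fix. Let $\Phi_\zeta$, $\zeta\in\C$, be the
local flow of $\xi$, and let $\chi\geq0$ be a bump function on $\C$ with
integral 1. On a smaller punctured neighborhood, depending on $R$, define
$$\ell_R(z)=\int_\C\ell(\Phi_{R\zeta}(z))\,\chi(\zeta)\,d\mu(\zeta).$$
This is plurisubharmonic, tends to $-\infty$ at $0$, and satisfies the same two
inequalities as $\ell$. Integration by parts in $\bar\zeta$ shows that
$\bar\xi\xi\ell_R=O(1/R)$. Fix $R$ so that $\bar\xi\xi\ell_R\leq c^2/2$.

Let $\eta$ be a cut-off function equal to 1 near $0$, and supported in a small
ball on which $\ell_R$ is defined and (ii) holds. For a fixed large $M$, the
function $\Psi=\eta\ell_R+M\psi$ is plurisubharmonic on $\bO-\{0\}$, and
$\xi\Psi\neq0$ there. Since $\xi(0)=0$, there is a small punctured ball $U$
about $0$ on which
$$\re\kappa\geq c,\qquad\re\xi\Psi\geq c,\qquad|\xi\Psi|\leq C,\qquad
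\bar\xi\xi\Psi\leq c^2 .$$
Given $n>0$, choose a smooth convex function $G$ which is constant near
$-\infty$, has $G'=n$ on $\Psi(\bO-U-\{0\})$, and satisfies
$G''\leq c^2/4C^2$. Then $\tilde u=G(\Psi)$ is smooth and plurisubharmonic on
$\bO$, with
$$\tilde p=\kappa+G'\xi\Psi,\qquad
\tilde A=G'\bar\xi\xi\Psi+G''|\xi\Psi|^2 .$$
On $U$, and so also at $0$, we have
$$|\tilde p|^2-2\tilde A\geq c^2(1+G')^2-2c^2G'-c^2/2\geq c^2/2 .$$
Elsewhere $|\tilde p|^2-2\tilde A\geq c'n^2$ for large $n$, with $c'>0$
independent of $n$.

Finally, take a collar of the boundary, disjoint from $U$, on which
$\re(\overline{\xi\Psi}\,\xi r)$ has a positive lower bound. Let $g$ be convex
and non-decreasing, with $g(t)=t$ near $0$, and such that $g(r)$ is constant
outside the collar. Put $\varrho=-g(r)$ and $v=e^{-\tilde u/2}\varrho$. Then
$-\log v$ is plurisubharmonic, and
$$e^{\tilde u/2}\cL[v]=(|\tilde p|^2-2\tilde A)\varrho
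-4\re(\bar{\tilde p}\,\xi\varrho)+4\bar\xi\xi\varrho .$$
This is positive outside the collar. Inside, it is at least
$c'n^2\varrho+c''ng'(r)-C'$, with constants independent of $n$. As
$\varrho+g'(r)$ has a positive lower bound, $\cL[v]>0$ on $\bO$ for large $n$.
For small $\epsilon>0$, the function $e^{-\epsilon|z|^2}v$ is then admissible.
\end{proof}

The existence and uniqueness statements of Theorems A and B now follow from
Proposition \ref{reduce} and the next result.

\begin{thm}\label{exist}
Suppose either that $\re\xi$ points strictly outward along $\p\Omega$, or that
$\Omega$ is the unit ball and $\xi$ is transverse. Then $\bO$ is diffeomorphic
to a closed ball, and $\xi$ generates the Lee foliation of exactly one
Przanowski metric.
\end{thm}
\begin{proof}
By Theorem \ref{crit}, it is enough to verify the hypotheses of Lemma
\ref{adm}.

In the first case, the backward flow $\Phi_{-t}$ maps $\bO$ into $\Omega$ for
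all real $t>0$. By the Earle-Hamilton theorem \cite{eh}, a holomorphic self-map
of a bounded domain with relatively compact image has a unique fixed point, to
which its iterates converge uniformly at a geometric rate. Take the fixed point
of $\Phi_{-1}$ as origin. By uniqueness it is fixed by the whole flow, and by
the Cauchy estimates $\Phi_{-t}\to0$ exponentially in $C^\infty(\bO)$. In
particular, the linear part of $\xi$ has the required eigenvalues. The function
$$\psi_0(z)=\int_0^\infty|\Phi_{-t}(z)|^2dt$$
is smooth and strictly plurisubharmonic on $\bO$, and $2\re\xi\psi_0=|z|^2$.
Its small sublevel sets are balls, and the flow identifies the rest of $\bO$
with a collar, so $\bO$ is a ball. Now choose $g$ as in the last proof, for a
collar on which $\re\xi r>0$, and set $\psi=\psi_0+Mg(r)$. Then
$\re\xi\psi>0$ away from $0$, and (iii) holds for large $M$.

In the second case, we use the observation of Douady and Ito \cite{ito} that
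transversality passes from the unit sphere to smaller spheres. Here is a proof.
Since $S^3$ is simply connected, $\xi|z|^2=e^\lambda$ on $S^3$ for some
continuous function $\lambda$. The homotopy $e^{-t\lambda}\xi$ joins $\xi$ to
an outward field, so $\xi$ has a zero, which an automorphism of the ball moves
to the origin. For $z\in S^3$, consider the holomorphic function
$$\zeta\mapsto\zeta^{-1}\textstyle\sum_j\xi^j(\zeta z)\bar z^j$$
on the unit disk. It equals $e^{\lambda(\zeta z)}$ on the unit circle, and so
has no zeros, by the argument principle. For $\zeta\neq0$, this says that
$\psi=|z|^2$ satisfies (i). For $\zeta=0$, it says that the numerical range of
the linear part of $\xi$ omits $0$. The numerical range is convex, so after
multiplying $\xi$ by a constant we may assume that it lies in the open right
half-plane. This gives (ii) and the condition on the eigenvalues. Condition
(iii) is clear.
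\end{proof}

Let us now look at the conformal infinity. By (\ref{H}), it is represented by
the restriction to $\p\Omega$ of
\begin{equation}\label{inf}
\gamma=\p v\cdot\bp v+\phi\cdot\bar\phi .
\end{equation}
The leaves of the foliation thus meet $\p\Omega$ in curves which are
$\gamma$-orthogonal to the complex tangent planes, and on these planes $\gamma$
is Hermitian. The CR structure of $\p\Omega$ can therefore be recovered from
$\gamma$ and the curves. This is enough to prove the last assertion of Theorem
A.

\begin{prop}
There are an integer $m$ and a closed, nowhere dense set $\mathcal Z$ of
$m$-jets of real hypersurfaces in $\C^2$ with the following property. If the
$m$-jet of $\p\Omega$ at some point lies outside $\mathcal Z$, then no
Przanowski metric on $\Omega$ has a non-zero Killing field.
\end{prop}
\begin{proof}
A Killing field $Y\not\equiv0$ of a Poincar\'e-Einstein metric extends smoothly
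to the boundary, and induces a conformal vector field there \cite[\S2.3]{ll}.
The induced field is not identically zero, since an isometry which is the
identity at infinity fixes a geodesic collar pointwise. As $\p\Omega$ is
connected, $Y\neq0$ on a dense subset of it. We will show that, at points of
this subset, the $m$-jet of $\p\Omega$ depends on only $O(m^2)$ parameters.

Near such a point, take coordinates $(x^1,x^2,x^3)$ on $\p\Omega$ with
$Y=\p/\p x^3$, and rescale $\gamma$ so that $|Y|=1$. Then $\gamma$ depends on
two variables only. Let $X$ be a unit vector field in the kernel of $\phi$, and
let $E$ span $T^{1,0}\p\Omega$. Thus $E$ is a null vector orthogonal to $X$.
Since $\phi\wedge d\phi=0$, the Lie derivative of $\phi$ along $X$ is a
multiple of $\phi$. By (\ref{inf}), the Lie derivative of $\gamma$ along $X$
therefore vanishes on $(E,E)$. Together with the tangential Cauchy-Riemann
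equations, this gives
$$\gamma(\nabla_EX,E)=0,\qquad \bar Ez^1=\bar Ez^2=0 .$$
Choose $j$ with $Ex^j\neq0$. These equations, along with $|X|=1$, can be solved
for the $x^j$-derivatives of $X$, $z^1$ and $z^2$. Hence the $m$-jet of
$(z^1,z^2)$ is determined by the $(m+1)$-jets of $\gamma$ and of the
restrictions of $X$, $z^1$, $z^2$ to the plane $x^j=0$. All of these are
functions of two variables, and the dependence is semi-algebraic.

The $m$-jet of $\p\Omega$ thus lies in a fixed semi-algebraic set of dimension
$O(m^2)$. Let $\mathcal Z$ be its closure. By density, the jet at every point
of $\p\Omega$ lies in $\mathcal Z$. But the space of all $m$-jets of
hypersurfaces has dimension at least $m^3/6$, so $\mathcal Z$ is nowhere dense
when $m$ is large.
\end{proof}

Formula (\ref{inf}) also shows which boundary-value problem has been solved.
The data $(\Omega,\xi)$ single out the conformal classes of the metrics
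$e^\psi\,\p r\cdot\bp r+\phi\cdot\bar\phi$, where $\psi$ is an arbitrary
function on $\p\Omega\cong S^3$. Under the hypotheses of Theorem \ref{exist},
exactly one of these classes is the conformal infinity of a Przanowski metric
on $\Omega$.

Two questions are left open. An anti-self-dual metric has many compatible
complex structures, so different data may give isometric metrics, and we have
not determined when they do. Nor do we know whether every transverse field on
every strictly pseudoconvex domain has an admissible function. If it does,
Theorem \ref{crit} would extend the classification of Theorem B to all such
domains.

\end{document}
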